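# Homoclinic Tubes in the Fermi–Pasta–Ulam–Tsingou Lattice at Arbitrarily Small Energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the periodic Fermi–Pasta–Ulam–Tsingou lattice near its equilibrium. First we obtain a closed formula for the six-wave coefficients of the Birkhoff normal form when the number of particles is prime. Then we locate a double resonance at which a Melnikov calculation produces a transversal homoclinic tube. Finally we construct symbolic dynamics near this tube, for all time and with any number of neutral directions, by minimizing an action. It follows that the $\alpha$-, $\beta$-, Morse and Lennard-Jones lattices of $N$ particles are chaotic at every sufficiently small energy $E>0$, provided that $N$ has a prime factor at least $5$. The topological entropy is at least $c(E/N)^{3/2}$, and the exponent is sharp when $N$ is prime.

## 1. Introduction

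The lattice of Fermi, Pasta, Ulam and Tsingou [9] was designed to display the onset of disorder in a weakly nonlinear chain, and it failed to do so. Izrailev and Chirikov [12] explained this by a threshold energy below which the motion is regular. Rink [16] and Henrici and Kappeler [11] later computed the Birkhoff normal form to fourth order, and deduced from KAM theory that in many cases most orbits of low energy are quasi-periodic. See [5] for a recent survey. These results leave open whether the threshold is a true one: does a given lattice have chaotic orbits at arbitrarily small energy?

The question is difficult for three reasons. 1. The Hamiltonian is fixed, so genericity theorems do not apply. 2. The normal form is integrable to fourth order, and near an equilibrium the splitting of separatrices is usually exponentially small. 3. When $N$ is prime there is no sublattice of shorter period, so many neutral directions must be controlled for infinite time.

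The closest earlier results known to us are the following. Umeno [18] studied non-integrability of nonlinear lattices by complex-analytic methods, which do not produce real chaotic orbits. Arioli and Zgliczyński [3] established symbolic dynamics for the Hénon–Heiles system, which is the three-particle $\alpha$-lattice, at the escape energy. The six-wave resonances used below appear in the non-rigorous theory of thermalization [15], [8]. We know of no earlier proof of positive entropy at arbitrarily small energy for any of the classical lattices.

Our setting resembles that of Li [14], who used a Melnikov function to construct transversal homoclinic tubes, in the sense of Silnikov [17], in a perturbed discrete Schrödinger lattice. Such a tube is a family of homoclinic orbits asymptotic to a center manifold of codimension two. Li obtained symbolic dynamics when the phase space is four dimensional. He pointed out that in general the center manifold is only locally invariant, so that orbits may drift out of it.

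We find a tube of this kind in the Fermi–Pasta–Ulam–Tsingou lattice, and use convexity to select orbits that do not drift. The result is positive entropy at every small energy, with the sharp power law (Theorems 7.1 and 7.2). The selection combines the barriers of Angenent [2] with a bound on the actions of minimizers in the spirit of Bernstein and Katok [6]. Minimization near homoclinic orbits of this type was used by Bessi [7]. Tree expansions and the rescaling at a resonance [4] are standard tools.

Section 2 states the hypotheses, and Section 3 computes the normal form. Section 4 introduces coordinates near a double resonance. Section 5 constructs the tube, and Section 6 the symbolic dynamics. Section 7 estimates the entropy, and Section 8 concludes.

## 2. Formulation of the Problem

Consider the Hamiltonian
$$
H=\sum_{j\in\mathbb Z/N}\Big(\tfrac12p_j^2+V(q_{j+1}-q_j)\Big)
$$
on the phase space $\sum q_j=\sum p_j=0$. Here $V$ is $C^\infty$, $V(0)=V'(0)=0$ and $V''(0)=1$. The strains $r_j=q_{j+1}-q_j$ satisfy $\sum r_j=0$ and
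$$
\ddot r_j=V'(r_{j+1})-2V'(r_j)+V'(r_{j-1}). \tag{2.1}
$$
Put $g_m=V^{(m)}(0)$, $\alpha=g_3$, $\beta=g_4$, $b=\beta-\alpha^2$, and
$$
A_0=g_6-7\alpha g_5+6\alpha^4+17\alpha^2b-4b^2,\qquad A_1=\tfrac12b(\alpha^2-b). \tag{2.2}
$$
Let $n\ge5$ be a prime divisor of $N$. We make two assumptions.

**(H1)** The numbers $d_k=\alpha^2-b\sin^2(\pi k/n)$, $1\le k\le n-1$, are all positive or all negative.

**(H2)** If $n\ge7$, then $(A_0,A_1)\ne(0,0)$. If $n=5$, then $b\ne0$ and $(1\pm\sqrt5)A_0+16A_1\neq0$ for both signs.

Under these assumptions we prove that, whenever $E/N>0$ is small enough, the level $\{H=E\}$ contains a compact invariant set of topological entropy at least $c(E/N)^{3/2}$. The constants depend only on $V$ and $n$.

**Remark 2.1.** Assumption (H1) holds for all $n$ if $\alpha\ne0$ and $\beta\le2\alpha^2$, and also if $\alpha=0\ne\beta$. Assumption (H2) holds for all $n$ if $A_1\ne0$ and $A_0/A_1$ is rational. Hence both hold, for every prime $n\geq5$, in the following cases:

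- the $\alpha$-lattice $V=r^2/2+\alpha r^3/6$, $\alpha\neq0$;
- the $\beta$-lattice $V=r^2/2+\beta r^4/24$, $\beta\neq0$;
- the Morse and Lennard-Jones lattices, for which the $g_m$ can be normalized to be rational, with $(\alpha,\beta)=(-3,7)$ and $(-21,371)$.

For $n\ge7$, (H2) holds for every anharmonic $V$ of degree at most four. For the integrable Toda lattice, $g_m=\alpha^{m-2}$ and $A_0=A_1=0$.

In Sections 3–6 we take $N=n$.

## 3. Normal Form Theory for the Lattice

### 3.1 Resonant Monomials

For $0\ne k\in\mathbb Z/N$, let $s_k=|\sin(\pi k/N)|$ and $\omega_k=2s_k$. There are normal modes $a_k$ with $\dot a_k=-i\,\partial H/\partial\bar a_k$, such that the quadratic part of $H$ is $H_2=\sum\omega_kJ_k$, where $J_k=|a_k|^2$, and
$$
r_j=\sum_k(z_{k,+}+z_{k,-})e^{2\pi ikj/N},\qquad z_{k,+}=\sqrt{\tfrac{\omega_k}{2N}}\,a_k,\quad z_{k,-}=\sqrt{\tfrac{\omega_k}{2N}}\,\bar a_{-k}.
$$
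We call $(k,\pm)$ a *wave*, with wave number $2\pi k/N$ and frequency $\pm\omega_k$.

Since $N$ is prime, the roots of unity $e^{2\pi ik/N}$, $1\le k\le N-1$, are linearly independent over $\mathbb Q$. Hence so are $\omega_1,\dots,\omega_{(N-1)/2}$. A monomial of total frequency zero is therefore a product of factors $J_k$ and $X_k=a_k\bar a_{-k}$. In particular its degree is even.

Birkhoff's procedure gives a local symplectic map $\Psi$, tangent to the identity and commuting with the lattice translation, such that
$$
H\circ\Psi=H_2+Z_4+Z_6+\dots+Z_{12}+O(|a|^{13}). \tag{3.1}
$$
Each $Z_m$ is homogeneous of degree $m$. Its monomials have total frequency zero and total wave number zero modulo $2\pi$. Since $N$ is odd, $Z_4$ depends only on $J$, and
$$
Z_6=h_6(J)+\sum_{k_1+k_2+k_3\equiv0}\Gamma_{k_1k_2k_3}X_{k_1}X_{k_2}X_{k_3}, \tag{3.2}
$$
where the sum runs over unordered triples of nonzero residues.

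### 3.2 A Tree Formula

For a set of waves with total wave number $K$ and total frequency $\Omega$, define
$$
G=\frac{4\sin^2(K/2)}{\Omega^2-4\sin^2(K/2)}\quad(K\notin2\pi\mathbb Z),\qquad G=0\quad(K\in2\pi\mathbb Z).
$$
For two waves with wave numbers $2\varphi,2\varphi'$ and frequencies $2\sigma\sin\varphi,\ 2\sigma'\sin\varphi'$, where $\sigma,\sigma'=\pm1$ and $\varphi+\varphi'\notin\pi\mathbb Z$, this becomes
$$
G=\frac{\cos(\varphi+\varphi')+\sigma\sigma'}{2\sin\varphi\sin\varphi'}. \tag{3.3}
$$
Here we used $\sin^2(\varphi+\varphi')=\sin^2\varphi+\sin^2\varphi'+2\sin\varphi\sin\varphi'\cos(\varphi+\varphi')$.

Given waves $\kappa_1,\dots,\kappa_m$ with both totals zero, consider the trees with these $m$ labelled leaves and with inner vertices of degree at least three. Give a vertex of degree $l$ the weight $g_l$. Give an inner edge the weight $G$ of the leaves on either side of it. Let $\mathcal T$ be the sum over all trees of the product of the weights.

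**Lemma 3.1.** *Suppose that $m=4$, or that $m=6$ and the waves are $(k_i,\pm)$, $i=1,2,3$, with $k_1+k_2+k_3\equiv0$. Then $\partial_{z_{\kappa_1}}\cdots\partial_{z_{\kappa_m}}Z_m=N\mathcal T$.*

Proof: Treat the $z_\kappa$ as independent complex variables, and restrict to the subspace $z=\sum_{i<m}t_ie_{\kappa_i}$. On it, the vector field of (3.1) is linear up to terms of degree $m-1$. For $m=4$ this is clear. For $m=6$ it holds because no two $k_i$ are opposite, so every $J_k$ vanishes on the subspace.

For a set $S\subset\{1,\dots,m-1\}$ with total wave number $K_S$, translation invariance shows that the coefficient of $\prod_{i\in S}t_i$ in $r_j\circ\Psi$ has the form $R_Se^{iK_Sj}$. We have $R_S=1$ for singletons, and $R_S=0$ if $K_S\in2\pi\mathbb Z$. The corresponding coefficient in $V'(r_j)-r_j$ is $F_Se^{iK_Sj}$, where
$$
F_S=\sum g_{l+1}R_{S_1}\cdots R_{S_l}
$$
is summed over the partitions of $S$ into $l\ge2$ blocks.

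Along the linear flow, $r\circ\Psi$ solves (2.1) through degree $m-2$. Comparing coefficients gives $R_S=G_SF_S$ for $2\le|S|\le m-2$. The denominators of $G_S$ are nonzero, by the computation leading to (3.3) and by (3.6) below.

Now use the identity $\mathcal X_H\circ\Psi=D\Psi\,\mathcal X_{H\circ\Psi}$ between Hamiltonian vector fields. Take the component along the variable conjugate to $z_{\kappa_m}$, and the coefficient of $t_1\cdots t_{m-1}$. The two terms containing the part of $\Psi$ of degree $m-1$ cancel, because the total frequency is zero. Thus $\partial Z_m/\partial z_{\kappa_m}$ and $(\partial(H-H_2)/\partial z_{\kappa_m})\circ\Psi$ have the same coefficient. The latter coefficient is $NF_{\{1,\dots,m-1\}}$. Unfolding the recursion gives $N\mathcal T$. $\Box$

For the monomial $J_kJ_l$ with $k\neq l$, formula (3.3) shows that the three possible edge weights add up to $-1$, so $\mathcal T=b$. For $J_k^2$ they add up to $\cot^2(\pi k/N)$, so $\mathcal T=b+\alpha^2/s_k^2$. This recovers the formula of [11]:
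$$
Z_4(J)=\frac b{8N}(\omega\cdot J)^2+\frac1{4N}\sum_kd_kJ_k^2. \tag{3.4}
$$

### 3.3 The Six-Wave Coefficients

**Lemma 3.2.** *Represent a triple in (3.2) by integers with $k_1+k_2+k_3=0$, and let $C=\prod_i\cos(\pi k_i/N)$. Then $\Gamma_{k_1k_2k_3}$ is a positive multiple of*
$$
\mathcal T=A_0+A_1/C. \tag{3.5}
$$

Proof: By Lemma 3.1 it suffices to compute $\mathcal T$. Let $\varphi_i=\pi k_i/N$. Since $N$ is odd, $\sin\varphi_i$ and $\cos\varphi_i$ are nonzero. Denote by $i^\sigma$ the wave with wave number $2\varphi_i$ and frequency $2\sigma\sin\varphi_i$. For $\{i,j,l\}=\{1,2,3\}$, set
$$
u_l=\frac{\cos\varphi_l}{2\sin\varphi_i\sin\varphi_j},\qquad v_l=\frac1{2\sin\varphi_i\sin\varphi_j}.
$$
By (3.3), the pair $\{i^+,i^-\}$ has weight $-1$, and the pair $\{i^\sigma,j^{\sigma'}\}$ has weight $u_l+\sigma\sigma'v_l$. A triple containing all three indices has weight zero. For the triple $\{i^+,i^-,j^\pm\}$ we have $K/2=\varphi_i-\varphi_l$ and
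$$
\sin^2\varphi_j-\sin^2(\varphi_i-\varphi_l)=\sin2\varphi_i\sin2\varphi_l\neq0, \tag{3.6}
$$
so its weight is $v_j^2/(4u_iu_l)-1$.

A tree with six leaves has at most one edge dividing them three and three. If it has none, it consists of a central vertex carrying single leaves and zero, one, two or three pairs. Therefore
$$
\mathcal T=g_6+\alpha g_5T_1+\alpha^2\beta T_2+\alpha^4T_3+T_*,
$$
where $T_m$ is the sum of the products of the weights of $m$ disjoint pairs. Enumerating the $15$, $45$ and $15$ terms gives
$$
\begin{aligned}
T_1&=-3+4\textstyle\sum u_l,\\
T_2&=3-4\textstyle\sum u_l+2\sum(u_l^2+v_l^2)+8\sum_{i<j}u_iu_j,\\
T_3&=-1-2\textstyle\sum(u_l^2+v_l^2)+8(u_1u_2u_3-v_1v_2v_3).
\end{aligned}
$$
The four trees joining $\{i^+,i^-,j^\pm\}$ to one edge have total weight $\beta+\alpha^2(2u_l-1)=b+2\alpha^2u_l$. Hence the trees with a middle edge contribute
$$
T_*=2\sum_j\Big(\frac{v_j^2}{4u_iu_l}-1\Big)(b+2\alpha^2u_i)(b+2\alpha^2u_l).
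$$

Let $P=\prod\sin\varphi_i$ and $\Xi=P^{-2}$. Because $\sum\varphi_i=0$,
$$
\sum\sin2\varphi_i=-4P,\qquad \sum\sin4\varphi_i=-32PC,
$$
$$
\sum\sin^2\varphi_i=2(1-C),\qquad \sum_{i<j}\sin^2\varphi_i\sin^2\varphi_j=(1-C)^2+P^2.
$$
Since $u_l=\sin2\varphi_l/4P$ and $v_l=\sin\varphi_l/2P$, these identities give
$$
\sum u_l=-1,\qquad \sum v_l^2=\tfrac12(1-C)\Xi,\qquad \sum u_l^2=\tfrac12+\tfrac12C(1-C)\Xi,
$$
$$
8u_1u_2u_3=C\Xi,\qquad 8v_1v_2v_3=\Xi,\qquad \sum u_lv_l^2=\tfrac18(4C-1)\Xi,
$$
$$
\sum u_l^2v_l^2=\tfrac1{16}\Xi\big(1-6C+2C(1-C)^2\Xi\big).
$$
Substituting, we find
$$
T_1=-7,\qquad T_2=10+(1-C)^2\Xi,\qquad T_3=-2-(1-C)(2+C)\Xi,
$$
$$
T_*=-b^2\Big(4+\frac1{2C}\Big)+\alpha^2b\Big(7+\frac1{2C}-(1-C)^2\Xi\Big)+\alpha^4\big((1-C)(1+2C)\Xi-2\big).
$$
With $\beta=b+\alpha^2$, all terms containing $\Xi$ cancel in $\mathcal T$, and (3.5) remains. $\Box$

## 4. Coordinate-Expressions Near a Double Resonance

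We now reduce a piece of each low energy level to the level $\{\hat H=0\}$ of a Hamiltonian
$$
\hat H=\mathcal H_\delta(x,y,\psi,Y)-e+I_0+\tfrac12|I'|^2+W, \tag{4.1}
$$
$$
\mathcal H_\delta=\tfrac12\big(Q_{11}y^2+2Q_{12}yY+Q_{22}Y^2\big)+\gamma_1\cos x+\delta\gamma_2\cos\psi .
$$
The canonical pairs are $(x,y)$, $(\psi,Y)$ and $(\vartheta,I)$, with $I=(I_0,I')\in\mathbb R\times\mathbb R^{N-4}$. The remainder $W$ depends on all the variables.

**Lemma 4.1.** *Assume (H1) and (H2). There are a positive definite matrix $Q$ with $Q_{12}\neq0$, and numbers $\gamma_1>0$, $\gamma_2\ne0$, $D>0$, with the following property. Given $\delta\in(0,1)$, $e\in\mathbb R$ and $R,\eta_0>0$, for every sufficiently small $E>0$ there are coordinates in which the flow on a piece of $\{H=E\}$ is that of (4.1) on $\{\hat H=0,\ |(y,Y,I)|\le R\}$. Moreover:*

1. *$\|W\|_{C^2}\le\eta_0$ for $|(y,Y,I)|\le R$.*
2. *The angles $x,\psi$ are well defined modulo $2\pi$ on the original phase space.*
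3. *$W$ is invariant under translation of $\vartheta$ by a lattice $\mathcal L\subset\mathbb R^{N-3}$, and every point of $\mathbb R^{N-3}$ lies within distance $D$ of $\mathcal L$.*
4. *The new time $\tau$ satisfies $|d\tau/dt|\asymp E^{3/2}$, with constants independent of $E$.*

Proof: We write the proof for $d_k>0$. If $d_k<0$, the same argument applies to $-H$, which only reverses time. Put $a_k=\sqrt{J_k}\,e^{-i\theta_k}$ and $\phi_k=\theta_k-\theta_{-k}$. The polynomials $Z_m$ depend on the angles only through the $\phi_k$.

*Choice of the resonances.* For the triple $(k,k,-2k)$ we have $C=\frac12t(1+t)$, where $t=\cos(2\pi k/N)$. Two different classes $\pm k$ give the same value of $C$ only if their values of $t$ add up to $-1$. This is impossible by the linear independence of the roots of unity. By (3.5) and (H2), $\Gamma_{k,k,-2k}$ therefore vanishes for at most one class.

If $N\ge7$, there are at least three classes, and we can choose $k$ with
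$$
\Gamma_{k,k,-2k}\ne0,\qquad \Gamma_{2k,2k,-4k}\ne0 .
$$
If $N=5$, the two values of $C$ are $(1\pm\sqrt5)/16$, and (H2) gives the same conclusion with $k=1$. Define integer vectors $\mathbf n_1,\mathbf n_2$ by
$$
\mathbf n_1\cdot\theta=2\phi_k-\phi_{2k},\qquad \mathbf n_2\cdot\theta=2\phi_{2k}-\phi_{4k}.
$$
Let $\langle u,v\rangle=\frac1{2N}\sum d_lu_lv_l$ and $Q_{ij}=\langle\mathbf n_i,\mathbf n_j\rangle$. This matrix is positive definite. We have $Q_{12}=-2d_{2k}/N$ if $N\geq7$, and $Q_{12}=2(d_1-d_2)/5$ if $N=5$. In both cases $Q_{12}\ne0$.

*Choice of the amplitudes.* We expand around $J=\varepsilon^2\rho$, where $\rho_l=\rho_{-l}>0$. If $N\ge7$, take a small $\lambda>0$ and set
$$
\rho_{2k}=1,\qquad \rho_k=\lambda,\qquad \rho_{4k}=\delta\lambda^2,\qquad \rho_l=\lambda^3\ \text{ for all other classes}.
$$
A triple in (3.2) carries the factor $\rho_{k_1}\rho_{k_2}\rho_{k_3}$. Since $N\ge7$ is prime, this factor is at most $\lambda^3$ except for the two chosen triples and their negatives. Hence
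$$
Z_6(\rho,\theta)=h_6(\rho)+\lambda^2\big[\gamma_1\cos(\mathbf n_1\cdot\theta)+\delta\gamma_2\cos(\mathbf n_2\cdot\theta)+O(\lambda)\big], \tag{4.2}
$$
with fixed $\gamma_1,\gamma_2\neq0$. The error is a trigonometric polynomial in $\phi$. If $N=5$, there are no other triples. We then take $\rho_1=1$, $\rho_2=\delta$ and $\lambda=\sqrt\delta$, and (4.2) holds without error.

*Rescaling.* Let $h=H_2+Z_4$ and $\omega^*=\nabla h(\varepsilon^2\rho)$. Then $\omega^*=\omega+O(\varepsilon^2)$ and $\omega^*_l=\omega^*_{-l}$. In particular $\omega^*\cdot\mathbf n_i=0$. Determine $\varepsilon\asymp\sqrt E$ from
$$
E=h(\varepsilon^2\rho)+\varepsilon^6h_6(\rho)+\lambda^2\varepsilon^6e,
$$
and put
$$
J=\varepsilon^2\rho+\lambda\varepsilon^3\hat J,\qquad \hat H=\frac{H\circ\Psi-E}{\lambda^2\varepsilon^6},\qquad \tau=\lambda\varepsilon^3t.
$$
Inside the hyperplane $\omega^*\cdot\hat J=0$, choose a basis $\mathbf e_i$ of the orthogonal complement of $\mathbf n_1,\mathbf n_2$, orthonormal for $\langle\cdot,\cdot\rangle$. Write
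$$
\hat J=y\,\mathbf n_1+Y\,\mathbf n_2+\lambda\varepsilon^3I_0\frac{\omega^*}{|\omega^*|^2}+\sum_iI_i'\,\mathbf e_i .
$$
The conjugate angles are $x=\mathbf n_1\cdot\theta$, $\psi=\mathbf n_2\cdot\theta$, $\lambda\varepsilon^3\omega^*\cdot\theta/|\omega^*|^2$ and $\mathbf e_i\cdot\theta$. The last two groups form $\vartheta$. We shift $x$ by $\pi$ if necessary to make $\gamma_1>0$.

The linear part of $h$ contributes exactly $I_0$ to $\hat H$. The quadratic part contributes $Z_4(\hat J)$. By (3.4) and $\omega\cdot\hat J=O(\varepsilon^2)$, it gives the quadratic terms of (4.1) up to $O(\varepsilon^2)$. The terms $Z_6,\dots,Z_{12}$ give the potential in (4.1), up to the $O(\lambda)$ error in (4.2) and an error $O_\lambda(\varepsilon)$.

These estimates hold in $C^2$. Indeed, the only unbounded coordinate vector field is the one conjugate to $I_0$, namely $(\lambda\varepsilon^3)^{-1}\omega^*\cdot\partial_\theta$, and it annihilates every $\phi_l$. The remainder in (3.1) contributes $O_\lambda(\varepsilon^7)$, and at most $O_\lambda(\varepsilon)$ after two derivatives. Choosing first $\lambda$ (when $N\geq7$) and then $E$ small proves assertion 1.

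Finally, consider the vectors $\theta\in2\pi\mathbb Z^{N-1}$ annihilated by $\mathbf n_1$ and $\mathbf n_2$. They form a fixed lattice of rank $N-3$. Its image under the uniformly bounded linear map $\theta\mapsto\vartheta$ is the required $\mathcal L$. $\Box$

## 5. Existence of Transversal Homoclinic Tubes

For $\delta=0$, the Hamiltonian $\mathcal H_0$ conserves $Y$, and
$$
\ddot x=Q_{11}\gamma_1\sin x,\qquad \dot\psi=\nu+\chi\dot x,\qquad \chi=\frac{Q_{12}}{Q_{11}}\ne0,\qquad \nu=\frac{\det Q}{Q_{11}}\,Y .
$$
Let $x_*(\tau)=4\arctan\exp(\sqrt{Q_{11}\gamma_1}\,\tau)$ be the separatrix, and set
$$
F(\nu)=\int_{-\infty}^\infty\dot x_*\,e^{i(\chi x_*+\nu\tau)}\,d\tau .
$$
This is the Fourier transform of a nonzero, exponentially decaying function. It is therefore analytic and not identically zero. Fix
$$
\nu>|\chi|\max\dot x_*\quad\text{with}\quad F(\nu)\ne0,
$$
and let $e$ be the value of $\mathcal H_0$ on the corresponding separatrix. We write this separatrix as a graph $y=y_*(x)$, extended periodically in $x$.

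On the separatrix $\partial_Y\mathcal H_0=\dot\psi>0$. Hence, for small $r$, $\delta$ and $W$, we can solve $\hat H=0$ in the form $Y=-\mathcal K(x,y,\vartheta,I,\psi)$ on the region
$$
\mathcal N=\{|y-y_*(x)|+|I|\le2r\}.
$$
On $\mathcal N$, $d\psi/d\tau$ is bounded below by a positive constant. With $\psi$ as time, the flow is generated by $\mathcal K$. Let $\mathcal K_\delta(x,y,I,\psi)$ denote $\mathcal K$ for $W=0$. Then $\|\mathcal K-\mathcal K_\delta\|_{C^2}\le C\|W\|_{C^2}$.

The Hessian of $\mathcal K_\delta$ in $(y,I)$ is positive definite. Indeed, up to the positive factor $\partial_Y\hat H$, it is the Hessian of $\hat H$ in $(y,Y,I)$ restricted to the tangent space of the level set. The latter Hessian is nonnegative, and its kernel is the $I_0$-axis. This axis is not tangent to the level set, because $\partial\hat H/\partial I_0=1$.

Put $k_\delta=\mathcal K_\delta|_{I=0}$. This Hamiltonian is $2\pi$-periodic in $x$ and $\psi$. The Hamiltonian $k_0$ is autonomous and has a saddle at $x=0$.

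**Lemma 5.1.** *For small $\delta>0$, the system $k_\delta$ has a hyperbolic $2\pi$-periodic solution $x^{\rm per}$ near the saddle, and a solution $\bar x$ near the separatrix going from $x^{\rm per}$ to $x^{\rm per}+2\pi$. The point $\bar x(0)$ stays in a fixed compact subinterval of $(0,2\pi)$. Along $\bar x$, the unstable manifold is a graph $y^u(x)$ for $\psi\le0$, and the stable manifold is a graph $y^s(x)$ for $\psi\ge0$. At $\psi=0$,*
$$
(y^u-y^s)'(\bar x(0))>0. \tag{5.1}
$$

Proof: We have $k_\delta=k_0+\delta k_1+O(\delta^2)$, with $k_1=\gamma_2\cos\psi/\partial_Y\mathcal H_0$. Along the separatrix, $\psi=\psi_0+\nu\tau+\chi x_*(\tau)$. Up to sign, the Melnikov function $\int\{k_0,k_1\}\,d\psi$ equals
$$
M(\psi_0)=\gamma_2\int\cos\psi\;d\Big(\frac1{\dot\psi}-\frac1\nu\Big)=-\frac{\gamma_2\chi}\nu\,\mathrm{Im}\big(e^{i\psi_0}F(\nu)\big),
$$
where we integrated by parts.

We use Melnikov's theorem [10, §4.5] in the following form. The saddle persists as a hyperbolic periodic orbit. Its unstable and stable manifolds are $C^1$-close to those of $k_0$, up to any fixed finite time. On the section $\psi=0$,
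$$
y^u-y^s=\pm\,\delta\,M(\psi_0(x))/\partial_yk_0+O(\delta^2)
$$
in $C^1$ on compact subintervals of $(0,2\pi)$. Here $\psi_0(x)=-\nu\tau-\chi x$, with $x=x_*(\tau)$.

The map $x\mapsto\psi_0(x)$ is a diffeomorphism onto $\mathbb R$, and $M$ has simple zeros with slopes of both signs. One of these zeros gives (5.1). $\Box$

When $W=0$, the actions $I$ are conserved, and Lemma 5.1 persists for small $I$. The union of the periodic orbits over $(\vartheta,I)$ is a normally hyperbolic manifold of codimension two in the energy level. The union of the orbits $\bar x$ is a transversal homoclinic tube in the sense of [14]. When $W\ne0$, the actions may drift until an orbit leaves $\mathcal N$. We deal with this next.

## 6. Symbolic Dynamics Near the Homoclinic Tubes

### 6.1 Generating Functions

Divide the $\psi$-axis into steps of length $\Delta=2\pi/m$, with $m$ large. Over one step, the derivative of the final position $(x',\vartheta')$ with respect to the initial momentum $(y,I)$ is $\Delta\,\mathrm{Hess}\,\mathcal K_\delta+O(\Delta^2)$. Hence this map is a diffeomorphism on the ball $|y-y_*(x)|+|I|<r$, and the corresponding arcs stay in $\mathcal N$. The same holds if $W$ is small in $C^2$.

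The action integral over the $j$-th step therefore defines a generating function $S_j(x,\vartheta,x',\vartheta')$. Its derivatives in the first and second pairs of arguments are minus the initial momentum and the final momentum. It is invariant under simultaneous translation of $\vartheta$ and $\vartheta'$ by $\mathcal L$.

For $W=0$ it has the form $S_j^0(x,x',\vartheta'-\vartheta)$. The gradient of $S_j^0$ in its last argument is $I$, and its Hessian in that argument is positive definite. Let $u_j(x,x')$ be the increment of $\vartheta$ along the arc with $I=0$, and put
$$
R_j(x,x')=S_j^0\big(x,x',u_j(x,x')\big).
$$
This is the generating function of $k_\delta$. It is $m$-periodic in $j$, it is invariant under $(x,x')\mapsto(x+2\pi,x'+2\pi)$, and $\partial_1\partial_2R_j<0$.

Set $w=\vartheta'-\vartheta-u_j(x,x')$. There is $r_1>0$ such that, for $|w|\le r_1$ and $(x,x')$ in a fixed neighborhood of the steps of the separatrix,
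$$
c|w|^2\le S_j^0-R_j\le C|w|^2,\qquad \partial_{x,x'}S_j^0=\partial_{x,x'}R_j+O(|w|),\qquad \|S_j-S_j^0\|_{C^1}\le\eta . \tag{6.1}
$$
Here $\eta$ can be made arbitrarily small by making $\|W\|_{C^2}$ small. We keep $m$ and $r_1$ fixed from now on.

For a sequence $x=(x_j)$, let
$$
\mathcal E_j(x)=\partial_2R_{j-1}(x_{j-1},x_j)+\partial_1R_j(x_j,x_{j+1}).
$$
This is the incoming minus the outgoing momentum at $j$. It decreases in $x_{j-1}$ and $x_{j+1}$. It vanishes on the sequences $x_j^{\rm per}=x^{\rm per}(j\Delta)$ and $\bar x_j=\bar x(j\Delta)$. Let $\mathcal J^{\rm per}$ and $\mathcal J$ be the linearizations of $\mathcal E$ at these two sequences.

### 6.2 Barriers

**Lemma 6.1.** *For small $\delta>0$ there are $\mu>0$ and a sequence $\xi_j\ge1$, tending to $1$ as $|j|\to\infty$, such that $\mathcal J^{\rm per}1\ge\mu$ and $\mathcal J\xi\ge\mu$.*

Proof: At $\delta=0$, the linearization at the saddle has the form
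$$
v\mapsto B\,(2v_j\cosh\Lambda-v_{j-1}-v_{j+1}),\qquad B,\Lambda>0 .
$$
It maps the constant sequence $1$ to a positive constant. Hence $\mathcal J^{\rm per}1\ge2\mu>0$ for small $\delta$, and $f=\max(0,\mu-\mathcal J1)$ has finite support.

Let $\zeta^u,\zeta^s$ be the solutions of $\mathcal J\zeta=0$ given by tangent vectors to the unstable and stable manifolds, normalized by $\zeta_0^u=\zeta_0^s=1$. Let $\zeta_j=\zeta_j^u$ for $j\le0$ and $\zeta_j=\zeta_j^s$ for $j\ge0$. By the graph property in Lemma 5.1, $\zeta$ is positive. It decays at both ends. The sequence $\mathcal J\zeta$ vanishes except at $j=0$, where it equals the positive number (5.1).

In particular $\zeta^u$ and $\zeta^s$ are independent. Variation of constants gives a solution of $\mathcal Jv=f$ that is a multiple of $\zeta^u$ for $j\ll0$ and a multiple of $\zeta^s$ for $j\gg0$. Thus $|v|\le C\zeta$ for some $C$, and $\xi=1+v+C\zeta$ has the required properties. $\Box$

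Fix such a $\delta$. Let $L$ be a large even integer. Divide $\mathbb Z$ into blocks of length $Lm$, the $i$-th block being centered at $Lmi$. Given a code $\mathbf c\in\{0,1\}^{\mathbb Z}$, define integers $n_i$ by $n_0=0$ and $n_{i+1}=n_i+\mathbf c_i$. For $j$ in the $i$-th block, put
$$
x_j^\pm=2\pi n_i+\begin{cases}x_j^{\rm per}\pm\varrho,&\mathbf c_i=0,\\[2pt] \bar x_{j-Lmi}\pm\varrho\,\xi_{j-Lmi},&\mathbf c_i=1.\end{cases}
$$

Choose $\varrho>0$ small. By Lemma 6.1 and Taylor's formula, $\pm\mathcal E_j(x^\pm)\ge\frac34\varrho\mu$ inside each block. The mismatch between the formulas in adjacent blocks tends to zero as $L\to\infty$. We can therefore fix $L$ so that, for every code,
$$
\pm\mathcal E_j(x^\pm)\ge\tfrac12\varrho\mu\qquad\text{for all }j. \tag{6.2}
$$
For small $\varrho$, the arcs
$$
\mathcal I_0=\{|x-x_0^{\rm per}|\le\varrho\},\qquad \mathcal I_1=\{|x-\bar x_0|\le\varrho\xi_0\}
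$$
are disjoint in $\mathbb R/2\pi\mathbb Z$.

### 6.3 Orbits with a Prescribed Code

**Theorem 6.1.** *There is $\eta_0>0$ such that the following holds whenever $W$ satisfies assertions 1 and 3 of Lemma 4.1. For every $\mathbf c\in\{0,1\}^{\mathbb Z}$ there is a solution that stays in $\mathcal N$ for all $\psi\in\mathbb R$ and satisfies $x(2\pi Li)\in\mathcal I_{\mathbf c_i}$ for all $i\in\mathbb Z$.*

Proof: Let $\eta$ be as in (6.1), and let $\ell=\lceil\eta^{-1/2}\rceil$. For an integer $T\ge\ell$, consider the action
$$
\mathcal A=\sum_{j=-T}^{T-1}S_j(x_j,\vartheta_j,x_{j+1},\vartheta_{j+1}).
$$
Fix $\vartheta_{-T}=0$ and $x_{\pm T}=\frac12(x^+_{\pm T}+x^-_{\pm T})$, and leave $\vartheta_T$ free. Impose the constraints
$$
x_j^-\le x_j\le x_j^+,\qquad |w_j|\le r_1,\qquad\text{where } w_j=\vartheta_{j+1}-\vartheta_j-u_j(x_j,x_{j+1}).
$$
The admissible set is compact and nonempty, so $\mathcal A$ has a minimizer. We show that no constraint is active there.

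*The constraints on $w$.* Take any window of $\ell$ consecutive steps. There is a vector $w^*$ with $|w^*|\le D/\ell$ such that
$$
\ell w^*-\sum_{\rm window}w_j\in\mathcal L .
$$
Replace each $w_j$ in the window by $w^*$, keeping all $x_j$ and all other $w_j$. For small $\eta$ the new configuration is admissible. The angles before the window are unchanged, and those after it are translated by a single vector of $\mathcal L$. So only the terms of $\mathcal A$ inside the window change. Minimality and (6.1) give
$$
c\sum_{\rm window}|w_j|^2\le\frac{CD^2}\ell+2\eta\ell .
$$
Thus $|w_j|\le C\eta^{1/4}<r_1$ for every $j$, uniformly in $T$ and $\mathbf c$.

*The constraints on $x$.* Suppose that $x_j=x_j^+$ for some $|j|<T$. Since $\mathcal E_j$ decreases in the neighboring variables, $\mathcal E_j(x)\ge\mathcal E_j(x^+)$. By (6.1), (6.2) and the bound on $w$,
$$
\frac{\partial\mathcal A}{\partial x_j}\ge\tfrac12\varrho\mu-C\eta^{1/4}>0
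$$
for small $\eta$. A small decrease of $x_j$, with all other positions fixed, is admissible and lowers $\mathcal A$. This is a contradiction. The case $x_j=x_j^-$ is symmetric.

The minimizer is therefore critical with respect to $(x_j,\vartheta_j)$ for all $|j|<T$. The momenta match at each such $j$, and the arcs form an orbit segment in $\mathcal N$. Translate it by $\mathcal L$ so that its angle $\vartheta$ at $\psi=0$ stays bounded, and let $T\to\infty$ along a subsequence. The limit is the required solution. $\Box$

## 7. Topological Entropy of the Lattice

By the entropy $h_{\rm top}$ of a flow we mean that of its time-one map.

**Theorem 7.1.** *Let $n\ge5$ be prime, and let $V$ satisfy (H1) and (H2). There are $c,e_0>0$, depending only on $V$ and $n$, with the following property. For every multiple $N$ of $n$ and every $E$ with $0<E/N\le e_0$, the level $\{H=E\}$ contains a compact invariant set $\Lambda_E$ such that*
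$$
h_{\rm top}(\Lambda_E)\ge c\,(E/N)^{3/2}.
$$

Proof: The $n$-periodic configurations form an invariant copy of the lattice with $n$ particles, with the same energy per particle. So we may assume $N=n$.

Take $Q,\gamma_1,\gamma_2,D$ from Lemma 4.1. Choose $e$ as in Section 5, then $\delta,L,\eta_0$ as in Section 6, and take $R$ large enough to cover $\mathcal N$. By Lemma 4.1, Theorem 6.1 applies for every small $E$.

The region $\mathcal N$ projects to a compact subset of $\{H=E\}$. Let $\Lambda_E$ be the maximal invariant set in this subset. On $\Lambda_E$ the angle $\psi$ is monotone in $t$, and $|d\psi/dt|\ge cE^{3/2}$. Hence $\Lambda_E\cap\{\psi=0\}$ is a compact global section. Let $\Pi$ be its return map in the direction of increasing $\psi$. The return time is at most $CE^{-3/2}$.

By Theorem 6.1, the map $\Pi^L$ realizes every itinerary through the disjoint compact sets $\{x\in\mathcal I_0\}$ and $\{x\in\mathcal I_1\}$. So $h_{\rm top}(\Pi)\ge L^{-1}\log2$.

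By Abramov's formula [1], the entropy of a suspended invariant measure is the entropy of the base divided by the mean return time. Together with the variational principle, this gives $h_{\rm top}(\Lambda_E)\ge cE^{3/2}$. $\Box$

The next theorem shows that the exponent cannot be improved when $N$ is prime, and that the condition $(A_0,A_1)\ne(0,0)$ is necessary for this power law. Let $\Sigma_E$ be the component of $\{H=E\}$ surrounding the equilibrium.

**Theorem 7.2.** *Let $N\ge5$ be prime and let $V$ be as in Section 2, without assuming (H1) or (H2). For small $E$, we have $h_{\rm top}(\Sigma_E)\le CE^{3/2}$. If $A_0=A_1=0$, then $h_{\rm top}(\Sigma_E)\le CE^2$.*

Proof: By (3.1) and Lemma 3.2, $H\circ\Psi=h(J)+O(|a|^{2m})$ for a polynomial $h$. Here $m=3$ in general, and $m=4$ if $A_0=A_1=0$. Let $v$ solve the linearized equations along an orbit in $\Sigma_E$, and let $U_k=2\,\mathrm{Re}(\bar a_kv_k)$ be the corresponding variation of $J_k$.

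We have $\dot a_k=-i\,\partial_kh(J)\,a_k+O(|a|^{2m-1})$, $\dot J_k=O(|a|^{2m})$ and $|a|\le C\sqrt E$. Linearizing these equations gives
$$
\frac d{dt}|v|\le CE^{1/2}|U|+CE^{m-1}|v|,\qquad \frac d{dt}|U|\le CE^{m-1/2}|v| .
$$
The norm $|v|+E^{(1-m)/2}|U|$ therefore grows at an exponential rate of at most $CE^{m/2}$. The entropy of a smooth flow on a compact manifold is at most the dimension times such a rate [13, Theorem 3.2.9]. $\Box$

## 8. Conclusion

We have shown that the periodic $\alpha$-, $\beta$-, Morse and Lennard-Jones lattices have no energy threshold for the existence of chaotic orbits when the number of particles has a prime factor at least $5$. For a prime number of particles,
$$
cE^{3/2}\le h_{\rm top}(\Sigma_E)\le CE^{3/2}
$$
for all small $E$. The chaos comes from the six-wave coefficient (3.5), and its rate is a power of the energy rather than exponentially small.

Several cases are not covered. For $N=2^a3^{a'}$, and for fixed ends, the resonances differ from those in Section 3. When (H1) fails, the action in Section 6 is indefinite and the minimization does not apply. We also make no claim about the Liouville measure of the chaotic set.
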